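\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newcommand{\teich}{\mathcal{T}}
\newcommand{\hthree}{\mathbb{H}^3}
\newcommand{\sphere}{\hat{\mathbb{C}}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\vis}{\operatorname{vis}}
\newcommand{\band}{\mathcal{B}}
\newcommand{\curves}{\mathcal{C}}
\newcommand{\strat}{\mathcal{S}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\title[Sharp and uniform bounded image theorems]{Sharp and uniform versions of Thurston's bounded image theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
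\begin{document}
\begin{abstract}
The bounded image theorem, proved by Lecuire and Ohshika, says that some iterate of Thurston's gluing map has bounded image. We determine exactly which iterates do, allowing cusps, and show that the dimension of the Teichm\"uller space is a sufficient exponent. When no essential annulus returns to the boundary component from which it starts, we bound the diameter of the image in terms of the Euler characteristic of the boundary alone. In particular, we prove Minsky's conjecture on the diameters of skinning maps of acylindrical manifolds.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
At the end of Thurston's proof of the uniformisation theorem for Haken manifolds, a hyperbolic structure on a glued manifold is found as a fixed point of a self-map of a Teichm\"uller space (see \cite{Mo,Mc2}). The bounded image theorem asserts that some iterate of this map has bounded image. Kent \cite{Ke} gave a proof for acylindrical manifolds, and Lecuire and Ohshika \cite{LO} proved it for closed atoroidal gluings in general. Two questions remain: which iterates have bounded image, and how large that image can be.

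We first fix the setting. Let $M$ be a compact orientable $3$-manifold, possibly disconnected, let $P\subset\partial M$ be a disjoint union of annuli and tori, and set $\partial_0M=\partial M\setminus P$. Our standing assumption is that $M$ has a geometrically finite hyperbolic structure with parabolic locus $P$ in which the group of each component of $\partial_0M$ is quasi-Fuchsian. For $P=\emptyset$, this means that $M$ is convex compact with incompressible boundary. Such structures are parametrised by $\teich=\teich(\partial_0M)$, on which we put the maximum of the Teichm\"uller metrics of the components. For $X\in\teich$, the group of a component $W$ uniformises $X|_W$ and a second surface $\sigma_W(X)\in\teich(\bar W)$. These are the coordinates of the {\em skinning map} $\sigma$. Let $\iota$ be an orientation-reversing involution of $\partial_0M$ preserving no component, let $N$ be the manifold obtained by gluing along $\iota$, and set $f=\iota_*\circ\sigma\colon\teich\to\teich$.

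An {\em essential annulus} is a map of an annulus into $M$ whose two ends are non-contractible, non-peripheral closed curves on $\partial_0M$, and which cannot be homotoped into $\partial_0M$ with its ends fixed. It need not be embedded. A {\em chain of length $n$} is a sequence of $n$ essential annuli, each of which begins at the $\iota$-image of the curve at which the previous one ends. Let $L\in\{0,1,\dots,\infty\}$ be the supremum of the lengths of chains.

\begin{theorem}\label{main}
Suppose that no component of $M$ is the product of a thrice-punctured sphere and an interval.
\begin{enumerate}[\rm(1)]
\item For $n\geq1$, the image of $f^n$ is bounded if and only if $n>L$.
\item If $N$ is atoroidal and none of its components is built only from $I$-bundle components of $M$, then $L$ is finite. Whenever $L$ is finite, $f^d$ has bounded image for $d=\dim_{\mathbb R}\teich$.
\item If no essential annulus has both ends on one component of $\partial_0M$, then for $n>L$ the diameter of $f^n(\teich)$ is bounded by a constant depending only on $\chi(\partial_0M)$.
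\end{enumerate}
\end{theorem}

The theorem of \cite{LO} concerns the case $P=\emptyset$, and its proof gives an exponent which is quadratic in the genus of the boundary of a finite cover of $M$. In that case (2) gives $3|\chi(\partial M)|$, and Example \ref{linear} shows that linear growth is necessary. We shall deduce Theorem \ref{main} from the following.

\begin{theorem}\label{uniform}
Let $S$ be a union of components of $\partial_0M$ such that no essential annulus has both ends on $S$. There is $D$, depending only on $\chi(S)$, such that if $X,X'\in\teich$ agree outside $S$, then $d(\sigma_V(X),\sigma_V(X'))\leq D$ for every component $V$ of $S$. In particular, if $(M,P)$ is acylindrical, the diameter of $\sigma(\teich)$ is bounded in terms of $\chi(\partial_0M)$ alone.
\end{theorem}

The last sentence was conjectured by Minsky (see \cite{BKM} and \cite[Conjecture 1.1]{LZ}). Kent \cite{Ke} bounded the diameter in terms of volume, and showed that no bound is independent of the boundary. Kent and Minsky \cite{KM} treated boundaries with deep collars, Bromberg, Kent and Minsky \cite{BKM} the images of thick Teichm\"uller rays, and Luo and Zhang \cite{LZ} reflection groups, for which their bound is even independent of the number of boundary components. A non-uniform relative bounded image theorem was proved by Brock, Bromberg, Canary and Minsky \cite{BBCM}.

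We do not know whether (3) holds without its hypothesis on annuli. In general, our bound depends on the boundary of the finite cover constructed in Lemma \ref{cover}.

\subsection{Outline}
To an infinitesimal deformation of a boundary surface we shall attach a {\em cost}, namely the rate at which it changes the Schwarzian derivative on the other side of the surface group. In Section \ref{estimates} we shall show that skinning surfaces move at a speed bounded by a uniform multiple of the cost, however complicated $M$ is. We shall also show that the cost of a deformation at distance $k$ from the skinning surface in the curve graph carries a factor $k^{-3/2}$. Since this is summable, any point can be joined to the mirror image of its own skinning surface by a path of bounded cost through noded surfaces. The endpoint is almost fixed by skinning, and uniform contraction confines all such points to a set of bounded diameter. This proves Theorem \ref{uniform}, in Section \ref{paths}. In Section \ref{conclusion}, using the topological preparations of Section \ref{topology}, we shall approximate $f^n$ by the skinning map of a tree of copies of $M$.

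Several ideas are borrowed. The link between iterates and chains, and the passage to a finite cover, are in \cite{LO}. Linear bounds for the lengths of chains were known \cite{BCSZ,DeB}, and Lemma \ref{chains} is a count of the same kind. The decay of harmonic deformations with depth, and the comparison of depth with distance in the curve graph, follow McMullen \cite{Mc3} and Brock and Bromberg \cite{BB}. Lemma \ref{contraction} adapts McMullen's amenability argument \cite{Mc1,Mc2}. Our paths are modelled on the hierarchies of Masur and Minsky \cite{MM}; paths through noded surfaces were used for acylindrical manifolds in \cite{BBB}.

\section{Preliminaries}\label{prelim}
In this section and in Sections \ref{estimates} and \ref{paths}, $S$ is as in Theorem \ref{uniform}, $M$ is connected, and the conformal structure outside $S$ is fixed. The letters $C$ and $c$ denote positive constants depending only on $\chi(S)$, and \lq bounded' means bounded by such a constant.

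\subsection{Noded surfaces and their groups}
Let $\overline\teich(S)$ be the augmented Teichm\"uller space, that is, the Weil--Petersson completion of $\teich(S)$. Its points are noded surfaces, and we call the components of the complement of the nodes {\em pieces}. By the hypothesis on $S$, the components of a multicurve on $S$ are primitive, pairwise non-homotopic in $M$, and not homotopic into $P$, so adding them to $P$ gives a pared manifold. Hence each $X\in\overline\teich(S)$ determines a geometrically finite group $\Gamma=\Gamma(X)$, and this marked group depends continuously on $X$ (Anderson and Lecuire \cite{AL}; see \cite[Theorem 5.6]{Du} for the general statement).

A subsurface $W\subset S$ is {\em admissible} for $X$ if it is a component of the complement of some, possibly none, of the nodes. Its group $G_W\subset\Gamma$ is a geometrically finite surface group whose non-peripheral parabolics come from the nodes inside $W$. The domain of discontinuity of $G_W$ consists of {\em outer} components, which are components of that of $\Gamma$ and uniformise the pieces in $W$, and one invariant simply connected {\em inner} component $U_W$. We set
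$$Y_W=U_W/G_W\in\teich(\bar W),\qquad F_W=\sphere\setminus U_W.$$
If $W$ is a component of $S$ and $X$ has no nodes, then $Y_W=\sigma_W(X)$. If $W'\subset W$, we choose $G_{W'}\subset G_W$, so that $U_W\subset U_{W'}$.

\begin{lemma}\label{malnormal}
Let $V$ and $W$ be admissible, and either equal or disjoint.
\begin{enumerate}[\rm(a)]
\item $G_W$ contains the centraliser in $\Gamma$ of each of its non-trivial elements.
\item A non-trivial element lies in $gG_Wg^{-1}$ for at most two cosets $gG_W$.
\item Let $g\in\Gamma$, with $g\notin G_W$ if $V=W$, and set $H=G_V\cap gG_Wg^{-1}$. Either $H$ is trivial and $gF_W\subset U_V$, or $H$ is generated by a parabolic which is peripheral in both groups and $gF_W\setminus U_V$ is its fixed point.
\end{enumerate}
\end{lemma}
\begin{proof}
No essential annulus has both ends on $S$. Hence two distinct lifts of $V$ or $W$ to the universal cover of $M$ are preserved by a common non-trivial element only if they lie on the two sides of a lift of a node or of an annulus of $P$. Together with the pared condition, this gives (a), (b) and the description of $H$. The limit sets of two geometrically finite subgroups meet in the limit set of their intersection, apart from points fixed by independent parabolics of the two subgroups \cite{SS}, and (a) excludes such points. Finally, $gF_W$ is the closure of a union of components of the domain of discontinuity of $\Gamma$. None of them is an outer component for $G_V$, so they all lie in $U_V$.
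\end{proof}

\subsection{Ends and quadratic differentials}
Let $U$ be a simply connected component of a domain of discontinuity, with hyperbolic metric $\rho$. The {\em end} over $U$ is the complement in $\hthree$ of the convex hull of $\sphere\setminus U$. It is foliated by geodesic rays normal to the hull, and we denote by $(z,t)$ the point at distance $t$ from the hull on the ray towards $z\in U$. By \cite{EM} and Koebe's theorem, the following hold for $t\geq1$.
\begin{enumerate}[(E1)]
\item The metric is uniformly bi-Lipschitz to $dt^2+e^{2t}\rho^2$.
\item The visual metric from $(z,t)$ is comparable to $e^t\rho$ at $z$. In this metric, the complement of the unit $\rho$-disc about $z$ has area at most $Ce^{-2t}$ and lies at distance at least $c$ from $z$.
\end{enumerate}
For a geometrically finite group, the unit neighbourhood of the convex core has finite volume. Hence a bounded function which is $O(e^{-2t})$ on all the ends is square integrable.

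For a hyperbolic surface $Y$ of finite area, let $Y^0$ be the complement of the cusp neighbourhoods bounded by horocycles of length $1$, and let $Y^1$ be the unit neighbourhood of $Y^0$. An integrable holomorphic quadratic differential $\phi$ on $Y$ has pointwise norm $|\phi|\rho^{-2}$, and $\|\phi\|_p$ denotes the $L^p$-norm of this function. The mean value inequality and the Fourier expansion in the cusps give
\begin{equation}\label{qd}
\begin{gathered}
|\phi|\rho^{-2}\leq C\|\phi\|_1\inj^{-2},\qquad \|\phi\|_p\leq C\|\phi\|_{L^p(Y^0)}\quad(p=1,2),\\
|\phi|\rho^{-2}\leq C\|\phi\|_1\exp(-e^{u})\quad\text{at depth $u$ in a cusp,}
\end{gathered}
\end{equation}
where $\inj$ is the injectivity radius.

\subsection{Curve graphs}
Let $\xi(W)$ be the number of curves in a pants decomposition of $W$. For $\xi(W)\geq1$, let $d_W$ be the distance in the curve graph, which is the Farey graph if $\xi(W)=1$. Inside $d_W$, a hyperbolic surface stands for one of its shortest closed geodesics that is simple. Curves of bounded length on surfaces at bounded Teichm\"uller distance are at bounded $d_W$-distance. By Bers's inequality, curves of bounded length on $X|_W$ or on $Y_W$ have bounded length in $\hthree/G_W$. We shall use Minsky's quasi-convexity theorem \cite[\S3]{Mi}: if two simple curves have bounded length in a type-preserving Kleinian surface group, then every vertex of a geodesic joining them is at bounded distance from a curve of bounded length.

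\section{Topological features}\label{topology}
\subsection{Coverings}
\begin{lemma}\label{cover}
There is a finite covering of $N$ in which the preimage $\tilde M$ of $M$ has no essential annulus with both ends on one component of $\partial_0\tilde M$.
\end{lemma}
\begin{proof}
We may assume that $N$ is connected. Let $G$ be the group of a component $W$ of $\partial_0M$, inside the Kleinian group $\Gamma$ of the corresponding component of $M$. An essential annulus from $W$ to itself corresponds to an element $g\in\Gamma\setminus G$ such that $G\cap gGg^{-1}$ contains a loxodromic. Its axis lies in the convex hulls of both limit sets and meets the non-cuspidal part, and $G$ acts cocompactly on the non-cuspidal part of its hull. Therefore such elements $g$ form finitely many double cosets $Gg_iG$.

The group of a properly embedded $\pi_1$-injective surface in a compact $3$-manifold is separable \cite[Theorem 1.1]{PW}. Hence there is a normal subgroup $K$ of finite index in $\pi_1(N)$ with $g_i\notin KG=GKG$ for every $i$ and every $W$. Then $K$ misses all the double cosets $Gg_iG$, and the covering associated with $K$ is as required.
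\end{proof}

\subsection{Chains of annuli}
\begin{lemma}\label{chains}
Under the hypothesis of Theorem \ref{main}, the following hold.
\begin{enumerate}[\rm(a)]
\item If $1\leq n\leq L$, some chain of length $n$ begins at a simple curve.
\item If $L$ is finite and $\teich$ is not a point, then $L<\dim_{\mathbb R}\teich$.
\item If $L=\infty$, then $N$ is not atoroidal, or one of its components is built only from $I$-bundle components of $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every essential annulus can be homotoped into an $I$-bundle or a solid torus of the characteristic submanifold of $(M,\partial_0M)$ \cite{JS}. Thus, if one end is a power of a simple curve, the other is the same power of a simple curve, and these simple curves are also joined by an essential annulus. If an end crosses itself or an end of another essential annulus, the annuli are vertical in one $I$-bundle. This bundle carries the subsurface filled by those ends homeomorphically onto the subsurface filled by the opposite ends. By induction on $n$, we obtain:
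\begin{itemize}
\item[$(*)$] if a connected union of closed geodesics, each beginning a chain of length $n$, fills a subsurface $R$, then every curve in $R$ that is not peripheral in $\partial_0M$ begins a chain of length $n$.
\end{itemize}
Such an $R$ contains a non-peripheral simple curve, unless it is a thrice-punctured sphere component of $\partial_0M$. In that case the $I$-bundle is an excluded component of $M$. This proves (a).

Let $\curves_n$ be the set of simple curves beginning a chain of length $n$, and let $\curves_0$ consist of all non-peripheral simple curves. Then $\curves_{n+1}\subset\curves_n$, and $\curves_{n+1}$ consists of the curves joined by an essential annulus to a curve of $\iota\curves_n$. Hence the sets decrease strictly until they become constant. By $(*)$, $\curves_n$ consists of the curves in finitely many disjoint subsurfaces $R_i$ with $\xi(R_i)\geq1$, together with finitely many curves crossing no member of $\curves_n$. Set $a_n=\sum\xi(R_i)$, and let $b_n$ be the largest size of a multicurve in $\curves_n$. Both are non-increasing. If $a_n=a_{n+1}$, the subsurfaces are unchanged, and if also $b_n=b_{n+1}$, so are the remaining curves. Since $a_0+b_0=\dim_{\mathbb R}\teich$, we obtain (b).

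If $L=\infty$, the sets stabilise at a non-empty set. If it has no subsurfaces $R_i$, it is finite, and some chain closes up. Otherwise, an $I$-bundle followed by $\iota$ carries each $R_i$ of maximal complexity onto another such, and we get a cycle of them. If they have a non-peripheral boundary curve, some chain closes up again. If not, the $I$-bundles are components of $M$ and make up a component of $N$. A closed chain, traversed twice if necessary, is a non-peripheral $\pi_1$-injective singular torus in $N$. This proves (c).
\end{proof}

\begin{example}\label{linear}
Penner's pseudo-Anosov map $h$ of a closed surface $\Sigma$ of genus $g\geq3$ is a rotation permuting the handles, composed with Dehn twists that meet only two adjacent handles \cite{Pe}. Let $u$ be a non-separating curve in one of these two. Obtain $M$ from $\Sigma\times[0,1]$ by a Dehn surgery on $u\times\{1/2\}$ which makes $u$ a square, and glue by $h$. A curve in the next handle begins a chain of length $g-2$. On the other hand, a chain can cross $M$ only along curves disjoint from $u$, and can turn back only at $u$. Since $u$ is not periodic, and $u$ and $h^k(u)$ fill $\Sigma$ for large $k$, we have $g-2\leq L<\infty$, whereas $\dim_{\mathbb R}\teich=12g-12$.
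\end{example}

\section{Infinitesimal deformations and their cost}\label{estimates}
\subsection{Harmonic forms}
Let $\lie$ be the space of holomorphic vector fields on $\sphere$. We use the invariant bilinear form on $\lie$ with $\langle a,(w-z)^2\partial_w\rangle=a(z)$. The flat bundle $\hthree\times\lie$ is identified with $T\hthree\otimes\mathbb C$, and its connection with $\nabla_\zeta\pm i\,\zeta\times$, where $\times$ is the cross product \cite[\S1]{HK}. Thus each point of $\hthree$ gives a norm on $\lie$, and the norms at points at distance $r$ differ by a factor at most $e^r$.

On any complete hyperbolic $3$-manifold, the Weitzenb\"ock formula gives $\|\beta\|\leq C(\|d\beta\|+\|\delta\beta\|)$ for square integrable $1$-forms with values in this bundle, with $C$ universal \cite[\S1]{HK}. Applying this to the part of $\beta$ orthogonal to all differentials of compactly supported sections, we get
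\begin{equation}\label{gap}
\Big|\int\langle\beta\wedge J\rangle\Big|\leq C\|d\beta\|_{L^2}\|J\|_{L^2}
\end{equation}
whenever $\beta,d\beta\in L^2$ and $J$ is a closed $L^2$ two-form.

Let $\mu$ be an essentially bounded Beltrami differential on $\sphere$, and $v$ a continuous vector field with $\bar\partial v=\mu$. For $x\in\hthree$, let $s(x)\in\lie$ be the orthogonal projection of $v$ with respect to the visual metric from $x$. The closed form $\omega_\mu=ds$ depends only on $\mu$, linearly and equivariantly.

Under the rotation group at $x$, Beltrami differentials contain only representations of spin at least $2$. Hence $\omega_\mu(x)$ is a symmetric traceless tensor, given by integrating $\mu$ against a smooth kernel, and $\delta\omega_\mu=0$. So $\omega_\mu$ is harmonic, and its norm at a point is bounded by a multiple of its $L^2$-norm on a ball about that point. For a symmetric traceless tensor, the equation $d\omega_\mu=0$ reads
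\begin{equation}\label{curl}
*d^\nabla\omega_\mu=\pm i\,\omega_\mu.
\end{equation}
Indeed, if $\omega$ is diagonal with eigenvalues $\lambda_i$ of sum zero, then $e_1\times\omega(e_2)-e_2\times\omega(e_1)=-\omega(e_3)$. Also, $v-s(x)$ is obtained from $\mu$ by a kernel with a singularity of Cauchy type. Writing $\vis_x$ for the visual measure, we thus have
\begin{equation}\label{visual}
|\omega_\mu|(x)\leq C\int|\mu|\,d\vis_x,\qquad |v-s(x)|\leq C\|\mu\|_\infty,
\end{equation}
the latter in the visual metric from $x$.

For a holomorphic quadratic differential $\phi$, set $\theta_\phi=\phi(z)(w-z)^2\partial_w\,dz$. This is a closed $\lie$-valued form, which we pull back to ends by $(z,t)\mapsto z$. Suppose that $\mu$ vanishes on $U$, and let $j(z)\in\lie$ be the $2$-jet of $v$ at $z\in U$. Then $dj=\theta_q$, where
\begin{equation}\label{kernel}
q(z)=\tfrac12v'''(z)=-\frac3\pi\int\frac{\mu(w)}{(w-z)^4}\,|dw|^2.
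\end{equation}
By (E2) and Cauchy's estimates for $v-s(x)$, at $x=(z,t)$ with $t\geq1$ we have
\begin{equation}\label{jet}
|s(x)-j(z)|+|\theta_q|\leq C\int|\mu|\,d\vis_x.
\end{equation}

\begin{definition}
Let $W$ be admissible, and $\mu$ a Beltrami differential on $X$ supported on $W$. Let $\mu_W$ be its lift to the outer components of $G_W$, extended by zero. Applied to $\mu_W$, formula \eqref{kernel} defines a quadratic differential $q_W$ on $Y_W$, and we set $\cost_W(\mu)=\|q_W\|_1$.
\end{definition}

Up to a constant factor, $q_W$ is the derivative of the Bers embedding. In particular, the cost depends only on the tangent vector represented by $\mu$. If $\mu$ is supported on an admissible $W'\subset W$, then $q_W$ is the sum of the translates of $q_{W'}|_{U_W}$ over $G_W/G_{W'}$. Hence $\cost_W(\mu)\leq\cost_{W'}(\mu)$.

\subsection{Bands}
For $0<\eps\leq1$ and $z\in U_W$, set
$$\tau_\eps(z)=3+\log\max\{1,\eps/\inj(z)\},$$
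where $\inj$ refers to $Y_W$. This function is $1$-Lipschitz for $\rho$. A {\em band} of $W$ is a set $\{\tau\leq t\leq\tau+1\}$ in the end over $U_W$, where either $\tau=\tau_\eps$ (the {\em source band}) or $\tau=\tau_1+1$ (the {\em test band}). Constants for the source band may depend on $\eps$, which will be fixed in terms of $\chi(S)$.

Given a band, let $\eta$ be the function on $\hthree$ equal to $\tau+1-t$ on the band, to $0$ on $\{t\geq\tau+1\}$, and to $1$ elsewhere. For a quadratic differential $\phi$ on $Y_W$, set $J_\phi=d\eta\wedge\theta_\phi$. This is a closed $G_W$-invariant form supported on the band. We denote by $\pi_*J_\phi$ the sum of its translates over $\Gamma/G_W$.

\begin{lemma}\label{bands}
\begin{enumerate}[\rm(a)]
\item A band projects into the $c$-thick part of $\hthree/\Gamma$, and a ball of bounded radius meets boundedly many of its translates.
\item We have $|J_\phi|\leq Ce^{-2t}|\phi|\rho^{-2}$. The $L^1$-norm of $J_\phi$ on $\hthree/G_W$ and the $L^2$-norm of $\pi_*J_\phi$ on $\hthree/\Gamma$ are at most $C\|\phi\|_1$.
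\item For every $G_W$-invariant Beltrami differential $\nu$ on $\sphere$,
$$\Big|\int_{\hthree/G_W}\langle\omega_\nu\wedge J_\phi\rangle\Big|=2\Big|\int_{Y_W}\nu\phi\Big|.$$
\end{enumerate}
\end{lemma}
\begin{proof}
By (E1), a point $x$ of the band is moved at least $c$ by every non-trivial element of $G_W$, and a bounded distance by some non-trivial $a\in G_W$. If a non-trivial $b\in\Gamma$ moved $x$ very little, $x$ would lie deep in a component of the thin part. Then $a$ would preserve this component and commute with $b$, so that $b\in G_W$ by Lemma \ref{malnormal}(a), a contradiction. Now, if a ball of bounded radius meets a translate of the band, only boundedly many elements of $\Gamma$ move its centre a bounded distance. Each translate meeting the ball supplies such an element, and (a) follows from Lemma \ref{malnormal}(b).

The pointwise bound in (b) follows from (E1) and (E2), and gives the $L^1$-bound. By \eqref{qd} and the choice of $\tau$, it also gives $|J_\phi|\leq C\|\phi\|_1$. By (a), $\pi_*J_\phi$ satisfies both bounds, hence the $L^2$-bound.

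For (c), let $v$ and $s$ be associated with $\nu$, and let $p(z)=(z,\tau(z)+h)$ with $0\leq h\leq1$. The vector field $\hat v(z)=s(p(z))(z)$ satisfies $\langle p^*\omega_\nu\wedge\theta_\phi\rangle=\phi\,\bar\partial\hat v\,d\bar z\wedge dz$. The difference $\hat v-v$ is $G_W$-invariant, and has finite supremum norm on $Y_W$ by \eqref{visual}. So Stokes's theorem gives $\int\phi\,\bar\partial\hat v=\int\phi\nu$. It remains to integrate over $h$.
\end{proof}

\subsection{The cost controls the skinning surfaces}
\begin{proposition}\label{effect}
Let $V$ and $W$ be admissible, and either equal or disjoint. If $\mu$ is supported on $W$, the infinitesimal deformation of $Y_V$ which it induces has Teichm\"uller norm at most $C\cost_W(\mu)$.
\end{proposition}
\begin{proof}
Write $G,U,q$ for $G_W,U_W,q_W$, and $G',U'$ for $G_V,U_V$. The deformation of $Y_V$ is represented by the restriction to $U'$ of $\mu_\Gamma=\sum_{g\in\Gamma/G}g_*\mu_W$. Let $\phi$ be a quadratic differential on $Y_V$ with $\|\phi\|_1=1$. Let $\band'$ be the test band of $V$, with function $\eta'$ and form $J'=J_\phi$. By Lemma \ref{bands}(c), it suffices to prove that
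$$I=\int_{\hthree/G'}\langle\omega_{\mu_\Gamma}\wedge J'\rangle\quad\text{satisfies}\quad|I|\leq C\|q\|_1.$$
Let $\band$ be the source band of $W$, with function $\eta$. Its points over the $\eps$-thin part of $Y_W$ are $C\eps$-thin, with $C$ independent of $\eps$. By Lemma \ref{bands}(a), we can fix $\eps$ so that these points lie in no translate of $\band'$.

Let $v,s,j$ and $\omega=ds$ be associated with $\mu_W$. Let $\kappa$ be the function rising linearly from $0$ at $t=\tau_\eps-1$ to $1$ at $t=\tau_\eps$, and constant on either side. Set
$$\tilde s=s+\kappa\,(j-s),\qquad\alpha=\eta\,d\tilde s,\qquad\beta=\sum_{g\in\Gamma/G}g_*(\omega-\alpha).$$
The form $\alpha$ is $G$-invariant, and $d\alpha=J_q$. The form $\omega-\alpha$ is supported in the end over $U$. By \eqref{visual} and \eqref{jet}, its norm is at most $C\|\mu\|_\infty$ times the visual measure of the outer components of $G$. The translates of these are disjoint, so the sum defining $\beta$ converges absolutely and has finite supremum norm. In the end over a component $\Omega$ for $\Gamma$, the term having $\Omega$ as an outer component vanishes, and the other terms add up to $O(e^{-2t})$ by (E2). Hence $\beta\in L^2(\hthree/\Gamma)$, and $d\beta=-\pi_*J_q$. Setting $H_g=G'\cap gGg^{-1}$, we have
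$$I=\int_{\hthree/\Gamma}\langle\beta\wedge\pi_*J'\rangle+\sum_{g\in G'\backslash\Gamma/G}I_g,\qquad I_g=\int_{\hthree/H_g}\langle g_*\alpha\wedge J'\rangle.$$
The first term is at most $C\|q\|_1$ in modulus, by \eqref{gap} and Lemma \ref{bands}(b). For the others, we shall prove the following.

\begin{claim}\label{crossing}
We have $|I_g|\leq C\|q\|_1\int_{(g\band\cap\band')/H_g}|J'|$.
\end{claim}

This will finish the proof. Indeed, each point lies in boundedly many of the sets $g\band$, so the sum of the right-hand sides is at most $C\|q\|_1\int_{\hthree/G'}|J'|\leq C\|q\|_1$.
\end{proof}

\begin{proof}[Proof of Claim \ref{crossing}]
Translating the data of $W$, we assume $g=1$ and write $H=H_g$. If $V=W$ and $G=G'$, then $\eta$ vanishes on $\band'$, and $I_g=0$. Otherwise Lemma \ref{malnormal}(c) applies.

When $H$ is generated by a parabolic with fixed point $p$, we first normalise $v$. In the cusp of $U$ at $p$, the form $dj$ decays doubly exponentially with the depth by \eqref{qd}, while the norm on $\lie$ changes at most exponentially. So $j$ has a limit in this cusp, which we subtract from $v$. Then $v$, $j$ and $\tilde s$ are $H$-equivariant. Moreover, in the norm at $(z,3)$,
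\begin{equation}\label{horocycle}
|j(z)|\leq C\|q\|_1
\end{equation}
for $z$ at bounded distance from the horocycle at $p$ covering a component of $\partial Y_W^0$.

The support of $\eta$ accumulates on $\sphere$ only in $F_W$, and $\band'$ only in $\partial U'$. Hence their intersection is compact if $H$ is trivial. If $H$ is parabolic, it is compact modulo $H$ apart from the part over the cusp of $U'$ at $p$. There $J'$ decays doubly exponentially, and $\tilde s$ grows at most exponentially. In both cases we may integrate by parts, and since $\tilde s=j$ on $\band$,
\begin{equation}\label{parts}
I_g=-\int_{(\band\cap\band')/H}d\eta\wedge\langle j,J'\rangle.
\end{equation}

By the choice of $\eps$, the set $\band\cap\band'$ lies over the $\eps$-thick part of $Y_W$. Cover the preimage of this part by the $G$-translates of boundedly many open unit discs $D_i\subset U$. Let $\mathcal D$ be the union of those discs $hD_i$ over which $\band$ meets $\band'$. For such a disc, $h^{-1}\band'$ meets the part of $\band$ over $D_i$, which has bounded diameter. By Lemma \ref{bands}(a), there are boundedly many possibilities for the coset $h^{-1}G'$, and this coset determines $Hh$. Thus $\mathcal D$ consists of boundedly many $H$-orbits of discs.

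Let $\mathcal D_0$ be a component of $\mathcal D$. If no two of its discs lie in one $H$-orbit, it has bounded diameter. Fix $z_0\in\mathcal D_0$. By \eqref{qd}, we have $|j-j(z_0)|\leq C\|q\|_1$ on the part of $\band$ over $\mathcal D_0$. Replacing $j$ by $j-j(z_0)$ there does not change \eqref{parts}. Indeed, the restriction of $d\eta\wedge d\eta'$ to that part is a closed form with compact support in the end over $U'$, and $\langle j(z_0),\theta_\phi\rangle$ is exact in that end, $U'$ being simply connected.

If two discs of $\mathcal D_0$ lie in one $H$-orbit, then some such pair is joined by a chain of boundedly many discs. So a point of $\mathcal D_0$ is moved a bounded distance by a non-trivial element of $H$. All of $\mathcal D_0$ is at bounded distance from the $H$-orbit of this point, and from the thick part. Hence it is at bounded distance from the horocycle, and \eqref{horocycle} holds on it.

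In either case, the integrand of \eqref{parts} can be taken to have norm at most $C\|q\|_1|J'|$.
\end{proof}

\subsection{Decay of the cost}
Fix an admissible $W$ with $\xi(W)\geq1$, and write $Y=Y_W$ and $Q=\hthree/G_W$. In the end of $Q$ over $Y$, consider the set $A=\{(z,t):z\in Y^1,\ t\geq3\}$, and let $r$ be the distance from $A$ in $Q$.

\begin{lemma}\label{agmon}
Let $\nu$ be a Beltrami differential supported on $Y^0$ with $|\nu|\leq1$, lifted to $U_W$ and extended by zero. Then $\int_{\{r\geq1\}}e^{3r/2}|\omega_\nu|^2\leq C$.
\end{lemma}
\begin{proof}
By \eqref{visual} and (E2), we have $|\omega_\nu|\leq Ce^{-2t}$ on the outer ends, and on the part of the inner end outside $A$. Hence $\omega_\nu\in L^2(Q\setminus A)$. The shell $\{0<r<1\}$ lies in the part $\{t\geq2\}$ of the inner end, so the integral of $|\omega_\nu|^2$ over it is bounded, by (E1).

Set $u=\min(r,1)\exp(\frac34\min(r,R))$ for a large $R$. The operator $*d^\nabla$ is formally self-adjoint and $Q$ is complete, so the Hermitian product of $*d^\nabla(u\omega_\nu)$ with $u\omega_\nu$ is real. Taking its imaginary part and using \eqref{curl}, we get
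$$\int u^2|\omega_\nu|^2\leq\int u\,|du|\,|\omega_\nu|^2\leq\frac34\int u^2|\omega_\nu|^2+C.$$
Now let $R\to\infty$.
\end{proof}

\begin{lemma}\label{depth}
Suppose that a curve $\gamma\subset W$ and a point $x\in Q$ satisfy one of the following.
\begin{enumerate}[\rm(a)]
\item $W$ is a piece, $\gamma$ is a shortest curve of $X|_W$, and $x$ lies in the outer end over $(X|_W)^1$, with $t\geq1$.
\item $\gamma$ is a node, and $x$ lies in the image of the test band of a component $W'$ of $W\setminus\gamma$, over $Y_{W'}^0$.
\end{enumerate}
Then $d_W(\gamma,Y)\leq Ce^{r(x)/2}$.
\end{lemma}
\begin{proof}
Take a geodesic of length $k=d_W(\gamma,Y)$ in the curve graph from $Y$ to $\gamma$. By quasi-convexity, there is a curve $b_i$ of bounded length in $Q$ at bounded distance from its $i$-th vertex. We discard the boundedly many $i$ for which $b_i$ is a node. For the others, let $\Sigma_i$ be a pleated surface realising $b_i$. It lies in the convex core and is a proper homotopy equivalence from $W$, relative to the peripheral cusps. So it meets every path from the inner end to an outer end.

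Fix a small $\delta>0$. If $\Sigma_i$ meets a non-peripheral component of the $\delta$-thin part of $Q$, the core of that component is short on $\Sigma_i$, because the thick part of a $\pi_1$-injective pleated surface cannot enter the deep thin part. Hence the core is at bounded distance from $b_i$, and the component meets boundedly many $\Sigma_i$. If $\Sigma_i$ meets a unit ball containing a $\delta$-thick point, it has there a loop of bounded length representing a non-peripheral simple curve, again at bounded distance from $b_i$. Only boundedly many homotopy classes have loops of bounded length meeting this ball. So the ball also meets boundedly many $\Sigma_i$.

Join $A$ to $x$ by a shortest geodesic. For small $\delta$, its endpoints are outside the peripheral $\delta$-cusps, by (E1). Replace each excursion into these cusps, of length $l$ say, by a horospherical arc of length $2\sinh(l/2)$. The resulting path has length at most $2\sinh(r(x)/2)$, so it meets at most $Ce^{r(x)/2}$ of the $\Sigma_i$. In case (a) it meets all of them, and we are done.

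In case (b) we prolong the path. In the end over $U_{W'}$, we follow the ray from $x$ down to the level $t=3$. We continue in this level to a cusp of $Y_{W'}$ corresponding to $\gamma$, crossing each thick part and each collar at most once. Then we go to an outer end inside the $\delta$-cusp of $\gamma$. By (E1), the added path consists of boundedly many arcs, each of which either lies in a non-peripheral $\delta$-thin component, or has bounded length and avoids the peripheral $\delta$-cusps. Hence it meets boundedly many $\Sigma_i$.
\end{proof}

\begin{proposition}\label{decay}
\begin{enumerate}[\rm(a)]
\item If $W$ is a piece of $X$ and $\mu$ is supported on $W$, then
$$\cost_W(\mu)\leq C\,(1+d_W(X,Y_W))^{-3/2}\|\mu\|_{L^2}.$$
\item If $\gamma\subset W$ is a node and $\mu$ is supported on a component $W'$ of $W\setminus\gamma$, then
$$\cost_W(\mu)\leq C\,(1+d_W(\gamma,Y_W))^{-3/2}\cost_{W'}(\mu).$$
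\end{enumerate}
\end{proposition}
\begin{proof}
Let $k$ be the distance appearing in the statement. Set $\nu=\bar q_W/|q_W|$ on $Y^0$ and $\nu=0$ elsewhere, so that $\cost_W(\mu)\leq C\int_Yq_W\nu$ by \eqref{qd}. Let $v$, $s$ and $\omega$ be associated with $\nu$.

(a) By the symmetry of the kernel in \eqref{kernel}, we have $\int_Yq_W\nu=\int_{X|_W}\mu\psi$, where $\psi=\frac12v'''$ on the outer component. So we have to bound $\|\psi\|_2$.

Let $z_0$ be a point of the outer component over $(X|_W)^0$. Choose upper half-space coordinates $(z;h)$ in which $z_0=0$ and $(z_0,T)=(0;1)$, where $T$ is a large universal constant. The cylinder $Z=\{|z|\leq2,\ h\leq2\}$ then lies in the part $\{t\geq1\}$ of the outer end over the unit $\rho$-disc about $z_0$. By \eqref{visual}, $s(z;h)(z)\to v(z)$ as $h\to0$, and the $h$-derivative of $s(z;h)(z)$ has modulus at most $C|\omega|(z;h)$. Integrating along vertical segments and along the level $h=1$, we get
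$$\int_{|z|\leq1}|v(z)-s(0;1)(z)|\,|dz|^2\leq C\|\omega\|_{L^2(Z)}.$$
Cauchy's estimate gives $|\psi|\rho^{-2}(z_0)\leq C\|\omega\|_{L^2(Z)}$. We square this and integrate over $z_0\in(X|_W)^0$. Each point of $\hthree$ belongs to $Z$ only for $z_0$ in a set of bounded area. Hence, by \eqref{qd}, $\|\psi\|_2^2$ is at most a bounded multiple of the integral of $|\omega|^2$ over the set of points in Lemma \ref{depth}(a). By that lemma and Lemma \ref{agmon}, the integral is at most $C(1+k)^{-3}$.

(b) Unfolding gives $\int_Yq_W\nu=\int_{Y_{W'}}q_{W'}\nu$. By Lemma \ref{bands}(b) and (c), this is at most $C\int_{Y_{W'}}|q_{W'}|\,m$, where $m(z)$ is the supremum of $|\omega|$ on the part of the test band of $W'$ over $z$. The band lies in the $c$-thick part of $Q$. So Lemma \ref{agmon} and the mean value inequality give $|\omega|\leq Ce^{-3r/4}$ on it; for $r\leq2$ this follows from \eqref{visual}. By Lemma \ref{depth}(b), we have $m\leq C(1+k)^{-3/2}$ on $Y_{W'}^0$. A point of the band lying over depth $u$ in a cusp is within distance $C(1+u)$ of the band over $Y_{W'}^0$, so that $m\leq C(1+k)^{-3/2}e^{Cu}$ there. By \eqref{qd}, the integral of $|q_{W'}|e^{Cu}$ over the cusps is at most $C\|q_{W'}\|_1$.
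\end{proof}

\section{Bounded skinning and paths}\label{paths}
\subsection{Uniform contraction}
\begin{lemma}\label{contraction}
There is $\lambda<1$, depending only on $\chi(S)$, such that for a piece $W$, the other pieces being fixed, the map $X|_W\mapsto Y_W$ is $\lambda$-Lipschitz.
\end{lemma}
\begin{proof}
Write $G=G_W$, and let $\mathcal I$ be the set of cosets $Gg\neq G$ in $\Gamma$. The coderivative takes a quadratic differential $\phi$ on $Y_W$ to $\psi=\sum_{\mathcal I}g^*\phi$ on $X|_W$. Suppose that $\|\phi\|_1=1$, so that $\int\sum|g^*\phi|\leq1$, and that $\|\psi\|_1\geq1-\delta$ with $\delta\leq1/2$. We shall bound $\delta$ from below.

Propositions \ref{effect} and \ref{decay}(a) give $\|\psi\|_2\leq C$. The $\eps$-thin part has area at most $C\eps$, so $|\psi|$ has integral at least $c$ over some component of the $c$-thick part. Such components, with their differentials, form a precompact family in which no limit differential vanishes identically. Hence there are two loops $a,b$ of bounded length at a point $z_0$, generating a free group of rank two, on the $c$-neighbourhood of which $\inj\geq c$ and $|\psi|\rho^{-2}\geq c$.

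Set $\Phi_g=g^*\phi/\psi$. Then $\sum\Phi_g=1$, and $\int\sum(|\Phi_g|-\operatorname{Re}\Phi_g)|\psi|\leq\delta$. Since $(\operatorname{Im}\Phi)^2\leq2|\Phi|(|\Phi|-\operatorname{Re}\Phi)$, the Cauchy--Schwarz inequality gives $\int\sum|\operatorname{Im}\Phi_g||\psi|\leq\sqrt{2\delta}$. The interior estimate for harmonic functions then gives $\sum|d\Phi_g|\leq C\sqrt\delta$ along the lifts of the loops. As $\Phi_g\circ a=\Phi_{ga}$, the vector $(\Phi_g(z_0))\in\ell^1(\mathcal I)$, which has norm at least $1$, is moved at most $C\sqrt\delta$ by $a$, and likewise by $b$.

By Lemma \ref{malnormal}(c), the group $\langle a,b\rangle$ acts on $\mathcal I$ with trivial or cyclic stabilisers. If $\delta$ could be arbitrarily small, the disjoint union of these actions would have an invariant mean. Its stabilisers being amenable, the free group of rank two would be amenable, which is absurd.
\end{proof}

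\subsection{Paths of bounded cost}
By an {\em arc} we mean a path of finite Weil--Petersson length in $\overline\teich(S)$ whose interior is a smooth path in one stratum, along which only one piece varies. A {\em path in $W$} is a finite concatenation of arcs along which $W$ is admissible and nothing changes outside $W$. Its {\em cost} is the integral of $\cost_W$ of its velocity. This is finite, by Proposition \ref{decay}(a) applied to the varying pieces.

\begin{lemma}\label{length}
Let $V$ be admissible, and either equal to or disjoint from $W$. Along a path in $W$, the surface $Y_V$ traces a continuous path whose Teichm\"uller length is at most $C$ times the cost.
\end{lemma}
\begin{proof}
By Proposition \ref{effect}, we only need to check continuity at an endpoint $X$ of an arc. By the same proposition, $Y_V$ has a limit $Y'$ there. The groups converge algebraically to $\Gamma(X)$. Hence the equivariant Riemann maps of the domains $U_V$ subconverge to a univalent map conjugating the Fuchsian group of $Y'$ to the group $G_V$ of $X$. Its image is invariant and has a quotient of finite area, so it is a component of the domain of discontinuity. By its orientation, it is the inner one. Thus $Y'$ is the surface $Y_V$ of $X$.
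\end{proof}

\begin{proposition}\label{key}
If $W$ is admissible for $X$ and $X'$, and they agree outside $W$, then they are joined by a path in $W$ of bounded cost.
\end{proposition}
\begin{proof}
We use induction on $\xi(W)$, the case $\xi(W)=0$ being trivial. All the points below agree with $X$ outside $W$. For a curve $\gamma$ in $W$, let $\strat_\gamma$ be the set of those having $\gamma$ as a node. We begin with three observations.

(i) {\em A point without nodes in $W$ is joined at bounded cost to $\strat_\gamma$, where $\gamma$ is its shortest curve in $W$.} Indeed, its Weil--Petersson distance from $\strat_\gamma$ is bounded \cite{Wo}, and Proposition \ref{decay}(a) applies.

(ii) {\em Any two points of $\strat_\gamma$ are joined at bounded cost.} This follows from the induction hypothesis, applied in turn to the one or two components of $W\setminus\gamma$.

(iii) {\em If $d_W(\gamma,\gamma')=1$, each point of $\strat_\gamma$ is joined to $\strat_{\gamma'}$ by a path such that any part of it on which $d_W(\gamma,Y_W)\geq k$ costs at most $C(1+k)^{-3/2}$.} If $\xi(W)\geq2$, we apply the induction hypothesis to the component of $W\setminus\gamma$ containing $\gamma'$, and use Proposition \ref{decay}(b). If $\xi(W)=1$, the sets $\strat_\gamma$ and $\strat_{\gamma'}$ are points, and we join them by the Weil--Petersson geodesic. Up to the mapping class group, there is only one such geodesic for each topological type of $W$. So its length is bounded, and the shortest curves along it are at bounded distance from $\gamma$. We conclude by Proposition \ref{decay}(a).

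We next join $X$ to a point which is almost fixed by skinning. By (i), we may assume that $X$ has a node in $W$. Let $Y$ be the surface $Y_W$ of $X$. Take a geodesic $\gamma_n,\dots,\gamma_0$ in the curve graph from this node to a shortest curve $\gamma_0$ of $Y$, and pass through $\strat_{\gamma_n},\dots,\strat_{\gamma_0}$ by means of (iii).

As long as $Y_W$ stays within distance $1$ of $Y$, we have $d_W(\gamma_k,Y_W)\geq k-C$. So the step leaving $\strat_{\gamma_k}$ costs at most $C(1+k)^{-3/2}$, and moves $Y_W$ by at most $C'(1+k)^{-3/2}$, by Lemma \ref{length}. Choose $k_0$, depending only on $\chi(S)$, with $\sum_{k\geq k_0}C'(1+k)^{-3/2}<1$. By continuity, $Y_W$ does stay within distance $1$ of $Y$ during all the steps with $k\geq k_0$, and their total cost is bounded. There are fewer than $k_0$ other steps, each of bounded cost. Thus we reach $\strat_{\gamma_0}$ at bounded cost.

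By (i) and (ii), we can go on at bounded cost to the point $Z$ whose restriction to $W$ is the mirror image $\bar Y$. Let $y\colon\teich(W)\to\teich(W)$ take a structure on $W$ to the mirror image of its $Y_W$. Lemma \ref{length}, applied to the whole path, gives $d(y(Z),Z)\leq C$.

In the same way, $X'$ is joined at bounded cost to a point $Z'$ with $d(y(Z'),Z')\leq C$. By Lemma \ref{contraction},
$$d(Z,Z')\leq2C+\lambda\,d(Z,Z'),$$
so $d(Z,Z')$ is bounded. The Teichm\"uller geodesic from $Z$ to $Z'$ has bounded cost by Proposition \ref{decay}(a), which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
We change $X$ into $X'$ one component of $S$ at a time. There are at most $|\chi(S)|$ components, and by Proposition \ref{key} and Lemma \ref{length} each change moves $\sigma_V$ a bounded distance.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{conclusion}
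Assume for the moment that no essential annulus has both ends on one component of $\partial_0M$. Let $D$ and $\lambda$ be constants of Theorem \ref{uniform} and Lemma \ref{contraction} valid for all $S$ with $|\chi(S)|\leq2|\chi(\partial_0M)|$.

For a component $W$ of $\partial_0M$, let $M_W^1$ be the component of $M$ containing $W$. Define $M_W^{k+1}$ by attaching to each component $V\neq W$ of $\partial_0M_W^1$ a copy of $M_{\iota V}^k$ along $\iota V$. We call $W$ the {\em root} of $M_W^k$, and the other components of $\partial_0M_W^k$ its {\em leaves}. Each leaf is a copy of a component of $\partial_0M$, so a point of $\teich$ puts a conformal structure on all the leaves.

An essential annulus in $M_W^k$ is homotopic to a concatenation of essential annuli in the copies of the components of $M$. By our assumption, it never leaves a copy through the surface by which it entered. As the copies are arranged in a tree, its two ends lie on different components. If it joins the root to a leaf, it yields a chain of length $k$.

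\begin{lemma}\label{tree}
The manifold $M_W^k$ satisfies the standing assumption. Let $y_W^k(Z,X)$ be the skinning surface of its root when the root carries $Z\in\teich(W)$ and the leaves carry $X\in\teich$. Then
$$d\big(y_W^k(Z,X),\sigma_W(f^{k-1}(X))\big)\leq kD.$$
\end{lemma}
\begin{proof}
For $k=1$, this is Theorem \ref{uniform} with $S=W$. Assume it for $k$. For a family $\mathbf X=(X_V)$ of structures on the components $V\neq W$ of $\partial_0M_W^1$, set
$$\Psi(\mathbf X)_V=\iota_*\,y_{\iota V}^k\big(\iota_*\sigma_V(Z,\mathbf X),X\big).$$
Skinning maps do not increase distances, and $y_{\iota V}^k$ is $\lambda$-Lipschitz in its first variable by Lemma \ref{contraction}. Hence $\Psi$ has a fixed point $\mathbf X$. For this point, along each surface of attachment, the conformal boundary of either side equals the skinning surface of the other. By Maskit's combination theorem (see \cite{Mo,Mc2}), the groups amalgamate to a geometrically finite structure on $M_W^{k+1}$, with the same groups and conformal structures on the root and the leaves.

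Thus the standing assumption holds, and $y_W^{k+1}(Z,X)=\sigma_W(Z,\mathbf X)$. By the induction hypothesis, each $X_V$ is within $kD$ of the $V$-coordinate of $f^k(X)$. Replacing $\mathbf X$ by these coordinates moves $\sigma_W$ by at most $kD$. Replacing $Z$ by the $W$-coordinate of $f^k(X)$ moves it by at most $D$ more, by Theorem \ref{uniform}.
\end{proof}

Now suppose that $L$ is finite, and set $n=L+1$. No essential annulus in $M_W^n$ has both ends on the union of the root and one leaf. By Theorem \ref{uniform}, changing the structure on one leaf moves the skinning surface of the root by at most $D$. There are at most $|\chi(\partial_0M)|^n$ leaves, so Lemma \ref{tree} gives
$$\operatorname{diam}f^n(\teich)\leq\big(2n+|\chi(\partial_0M)|^n\big)D.$$
The images of higher iterates are contained in $f^n(\teich)$, and $n$ is bounded in terms of $\chi(\partial_0M)$ by Lemma \ref{chains}(b). This proves (3).

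For general $M$, take the covering given by Lemma \ref{cover}. Lifting conformal structures embeds $\teich$ isometrically in $\teich(\partial_0\tilde M)$, and intertwines the two gluing maps. Chains in $\tilde M$ project to chains in $M$. Hence, by (3), the image of $f^n$ is bounded whenever $n>L$.

Conversely, suppose that an essential annulus runs from $\gamma$ to a curve $\gamma'$ on a component $W$. Then a component of the domain of discontinuity lying over $\gamma$ is contained in $U_W$, and is invariant under the element representing $\gamma'$. By the Schwarz lemma, the length of $\gamma'$ on $\sigma(X)$ is at most that of $\gamma$ on $X$. If $n\leq L$, Lemma \ref{chains}(a) gives a chain of length $n$ beginning at a simple curve. As this curve is pinched on $X$, the length of a fixed curve on $f^n(X)$ tends to $0$. So the image of $f^n$ is unbounded, which proves (1).

Finally, (2) follows from (1) and Lemma \ref{chains}(b) and (c). \qed

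\end{document}
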